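\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\title{Toric Manifolds, $K$-Stability and\\ Eventual Regularity of the Calabi Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a toric K\"ahler manifold of dimension $n\ge2$ whose polytope $P$ is uniformly relatively $K$-stable. We show that the weak modified Calabi flow starting from any convex function $u_0\in L^n(P)$ is smooth after time $C(P)(1+\|u_0\|_{L^n})$ and converges exponentially to an extremal metric. Neither long time existence nor a curvature bound is assumed. In particular, Donaldson's conjecture on the convergence of the Calabi flow to an extremal metric holds for torus invariant metrics on toric manifolds of every dimension. The linear bound on the time is optimal, and for $n\ge3$ the exponent $n$ cannot be lowered.
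\end{abstract}

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of complex dimension $n$. The Yau--Tian--Donaldson program relates the extremal metrics of a K\"ahler class to stability, and the Calabi flow is a natural way to look for them. Chen conjectured that this flow exists for all time. Donaldson's picture of its limit \cite{D2} contains the following statement.

\begin{conj}\label{conj}
Suppose that $[\omega]$ contains an extremal metric. If a Calabi flow in $[\omega]$ exists for all time, then modulo automorphisms it converges smoothly to an extremal metric.
\end{conj}

Huang \cite{H1} proves exponential convergence for invariant metrics on relatively $K$-stable toric surfaces, assuming that the flow exists for all time with uniformly bounded Riemannian curvature. He extends this to uniformly $K$-stable toric manifolds in \cite{H2}, and in \cite{H3} he assumes instead bounds on the Ricci curvature and the Sobolev constant. See also Sz\'ekelyhidi \cite{S2}. On surfaces no such assumption is needed any more: Chen--Li--Wang--Zheng \cite{CLWZ} prove long time existence, and deduce convergence from the work of Li--Wang--Zheng \cite{LWZ}.

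Much less is known when $n\ge3$. The smooth convergence theorems that we know for large initial data of general toric type need a curvature bound along the flow, for instance on the scalar curvature in $L^\infty$ \cite{LWZ} or in $L^p$ with $p>n$ \cite{LZZ}. Such bounds can fail: OpenAI \cite{O} constructs a $U(10)$-invariant metric on $\mathbb{CP}^{10}$ whose flow is singular in finite time. Streets' weak flow \cite{St} continues through singularities. Berman--Darvas--Lu \cite{BDL} show that it converges to a cscK metric when there is one, but the convergence is only in the $d_1$ distance.

In this paper we remove both hypotheses on the flow from Huang's theorem, in every dimension. Let $X$ be toric with Delzant polytope $P$, and $n\ge2$. By the \emph{weak flow} we mean the gradient flow $u(t)$ of the modified Mabuchi energy on the convex functions in $L^2(P)$. It exists for all time, and it equals the smooth modified Calabi flow of symplectic potentials as long as the latter exists. In the next three theorems $P$ is uniformly relatively $K$-stable. Equivalently, there is an extremal symplectic potential $U$. All constants depend only on $P$ and on their index. We first control the potential.

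\begin{thm}\label{C0}
If $N\ge1$ and $\|u(0)\|_{L^n(P)}\le N$, then $|u(t)|\le CN$ for all $t\ge CN$.
\end{thm}

The next theorem takes the place of a curvature bound. Here $\varphi_u$ is the K\"ahler potential of $u$ relative to the extremal metric.

\begin{thm}\label{reg}
There is $\eps_0>0$ with the following property. If $t_0>2$ and $|u-U|\le\eps\le\eps_0$ on $[t_0-2,t_0]\times P$, then $u$ is a smooth solution for $t$ near $t_0$, and
$$\|u(t_0)-U\|_{C^2(X)}\le C\eps,\qquad \|\varphi_{u(t_0)}\|_{C^k(X)}\le C_k\quad\text{for all }k.$$
\end{thm}

These lead to our main result.

\begin{thm}\label{main}
Let $u_0\in L^n(P)$ be convex, for example the symplectic potential of any invariant K\"ahler metric. There is $T\le C(1+\|u_0\|_{L^n})$ such that for $t\ge T$ the weak flow starting from $u_0$ is a smooth modified Calabi flow $\omega(t)$. Moreover, there is an extremal metric $\omega_\infty$ in the same class such that
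$$\|\omega(t)-\omega_\infty\|_{C^k(\omega_\infty)}\le C_k\,e^{-c(t-T)}\qquad\text{for all } t\ge T,\ k\ge0 .$$
\end{thm}

\begin{cor}
Conjecture \ref{conj} holds for torus invariant metrics on toric manifolds. If the class contains an extremal metric and such a flow exists for all time, then its curvature is uniformly bounded and the modified flow converges exponentially.
\end{cor}

\begin{rmk}
For surfaces, the stability assumed in \cite{H1} implies uniform stability \cite[Section 2.3]{H1}, so Theorem \ref{main} contains the convergence theorem of that paper. It also applies to the example of \cite{O}: after the singularity, the weak flow becomes smooth again and converges to a Fubini--Study metric. In Section \ref{disc} we show that the exponent $n$ and the bound on $T$ are sharp.
\end{rmk}

The flow has order four and no maximum principle. Our substitute is the $L^2$ distance from $u(t)$ to the convex functions whose value at a given point is at most $k$. The nearest such function can be found explicitly, and passing to it decreases the boundary integral over the facets through that point. This is in the spirit of Brezis' criterion for invariant convex sets \cite{B}, and it allows us to run De Giorgi's iteration. The proof of Theorem \ref{reg} follows the blow-up scheme of Evans \cite{E} and Savin \cite{Sa}, with a cut-off designed to preserve convexity up to $\partial P$.

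\section{Notations and Setup}

Unless we say otherwise, $c$ and $C$ are positive constants depending only on $P$.

\subsection{Toric Geometry}

We refer to \cite{A,Ap,D1,G} for this material. Write $P=\{l_j\ge0\}\subset\R^n$, where the $dl_j$ are primitive integral. On the facet $\{l_j=0\}$, the measure $d\sigma$ is the Euclidean one divided by $|dl_j|$. Let $u_G=\frac12\sum l_j\log l_j$. The space $\cH$ of symplectic potentials consists of the $u\in u_G+C^\infty(P)$ such that $D^2u$ is uniformly equivalent to $D^2u_G$ on the interior $P^\circ$. In action-angle coordinates $(x,y)$, each $u\in\cH$ defines a K\"ahler metric on the symplectic manifold $(X,\omega)$, with scalar curvature $R_u$:
$$g_u=u_{ij}\,dx_idx_j+u^{ij}\,dy_idy_j,\qquad R_u=-(u^{ij})_{ij}.$$
For $V\in\cH$ and $f\in C^\infty(P)$ we have Donaldson's formula
\begin{equation}\label{ibp}
\int_{P}V^{ij}f_{ij}=2\int_{\partial P}f\,d\sigma-\int_PR_Vf .
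\end{equation}
We identify functions on $P$ with functions on $X$ invariant under the torus $\T$, and normalize the volume of $X$ so that it pushes forward to $dx$. Being $C^\infty$ means the same on $P$ and on $X$, but $C^k$ norms are always taken on $X$.

A \emph{vertex chart} uses as coordinates $x_1,\dots,x_n$ the functions $l_j$ that vanish at a given vertex. Each point of $P$ has a vertex chart in which all the other $l_j$ are at least $c$ at that point. We call such a chart \emph{adapted} to the point.

Let $\cC$ be the set of convex functions in $L^2(P)$, extended to $\partial P$ by lower semicontinuity, possibly with the value $+\infty$. Bounded elements of $\cC$ are continuous on $P$. For each $p\in P$, the map $u\mapsto u(p)$ is lower semicontinuous on $\cC$. We use two standard inequalities for a convex function $f$ on a convex polytope $\Pi$:
\begin{align}
\inf_\Pi f&\ge-\frac{C}{|\Pi|}\int_\Pi|f|,\label{inf}\\
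\|f\|_{L^{n/(n-1)}(\Pi)}&\le C\int_{\partial\Pi}f\qquad\text{if }f\ge0.\label{sob}
\end{align}
The constants do not depend on $\Pi$. For the first, average $f(x)\ge2f(\frac{x+x'}2)-f(x')$ over $x'\in\Pi$. For the second, bound $f(x)$ by the sum of its values at the ends of each coordinate chord through $x$, and apply the Loomis--Whitney inequality.

\subsection{The Modified Calabi Flow and Its Weak Form}

Let $\theta$ be the affine function for which
$$\cL(f)=2\int_{\partial P}f\,d\sigma-\int_P\theta f$$
vanishes on affine functions. The modified Calabi flow \cite{HZ} is $u_t=\theta-R_u$. It differs from the Calabi flow $u_t=\underline R-R_u$ by the affine function $t(\theta-\underline R)$, that is, by a one parameter group of automorphisms. For $u\in\cC$ with $\int_{\partial P}u<\infty$, the modified Mabuchi energy is
$$\cM(u)=-\int_P\log\det D^2u+\cL(u),$$
where $D^2u$ is the absolutely continuous part of the Hessian. We put $\cM=+\infty$ on the rest of $L^2(P)$.

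Let $h(A)=\tr A-n-\log\det A\ge0$. For $V\in\cH$ and $u\in\cC$, put
$$A=(D^2V)^{-1/2}D^2u\,(D^2V)^{-1/2},\qquad \cE_V(u)=\int_Ph(A)+\int_{P^\circ}V^{ij}(u_{ij})_{\rm sing}.$$
Statements like the next lemma go back to \cite{D1}. We prove the form that we need.

\begin{lem}\label{energy}
The functionals $\cM$ and $\cE_V$ are convex and lower semicontinuous on $\cC$, and
\begin{equation}\label{split}
\cM(u)=\cM(V)+\cE_V(u)+\int_P(R_V-\theta)(u-V).
\end{equation}
The set $\cH$ is dense in $\cC$. If $u$ is bounded and $\cM(u)<\infty$, then there are $u_m\in\cH$ with $u_m\to u$ uniformly and $\cM(u_m)\to\cM(u)$.
\end{lem}

\begin{proof}
Put the origin in $P^\circ$ and write $f_\lambda(x)=f(\lambda x)$ for $\frac12<\lambda<1$. We first extend (\ref{ibp}) to $f=u\in\cC$, the left side being the mass of a measure on $P^\circ$. We may assume $u\ge u(0)=0$. By mollification, (\ref{ibp}) holds for $u_\lambda$ for all but countably many $\lambda$. As $\lambda\uparrow1$ the right side converges, because $u_\lambda\uparrow u$. The left side is $\lambda^{2-n}\int_{\lambda P^\circ}V^{ij}(x/\lambda)u_{ij}$. Since $l_j(x)\ge\lambda l_j(x/\lambda)$, we have $V^{ij}(x/\lambda)\le CV^{ij}(x)$ as matrices. So the left side converges too, by Fatou's lemma or dominated convergence. This proves (\ref{split}). The functional $\cE_V$ is a nonnegative convex integral functional of the Hessian measure, so it is lower semicontinuous \cite[Theorem 2.34]{AFP}.

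Let $\tilde u_\lambda$ be a fine mollification of $u_\lambda$. As $D^2(u_G)_\lambda\le\lambda D^2u_G$, the function $\tilde u_\lambda+u_G-(u_G)_\lambda$ lies in $\cH$, and its Hessian is at least $D^2\tilde u_\lambda$. It tends to $u$ in $L^2$, and uniformly if $u$ is bounded. In that case the concavity of $\log\det$ shows that the upper limit of its energy is at most $\cM(u)$.
\end{proof}

By \cite[Chapter III]{B}, for each $u_0\in\cC$ there is a unique continuous path $u:[0,\infty)\to\cC$ starting from $u_0$, locally Lipschitz in $L^2$ for $t>0$, such that for almost every $t$
\begin{equation}\label{VI}
\langle u_t,u-v\rangle\le\cM(v)-\cM(u)\qquad\text{for all }v\in\cC .
\end{equation}
This is the weak flow, the toric form of the construction in \cite{St}. It does not increase $L^2$ distances, and $\cM(u(t))$ is finite and nonincreasing for $t>0$. It commutes with adding an affine function $l$, and it preserves $\langle u,l\rangle$. By (\ref{split}) with $V=u(t)$, smooth solutions satisfy (\ref{VI}).

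\subsection{Relative $K$-Stability}

\begin{defn}
Fix $x_0\in P^\circ$. The polytope $P$ is \emph{uniformly relatively $K$-stable} if there is $c>0$ such that $\cL(f)\ge c\int_{\partial P}f\,d\sigma$ for all continuous convex $f$ with $f\ge f(x_0)=0$.
\end{defn}

This holds if and only if there is $U\in\cH$ with $R_U=\theta$, that is, if and only if the class contains an extremal metric. Necessity is due to Chen--Li--Sheng \cite{CLS}. Sufficiency follows from Chen--Cheng \cite{CC} and He \cite{He2}; see \cite{Ap}. From now on we assume it, and we fix $U$ orthogonal to the affine functions. Taking $v=U$ in (\ref{VI}) gives
\begin{equation}\label{decay}
\frac12\frac{d}{dt}\|u-U\|_{L^2}^2\le-\cE_U(u),\qquad\text{hence}\qquad
\cE_U(u(t))\le\frac{\|u(s)-U\|^2_{L^2}}{2(t-s)}\quad(t>s).
\end{equation}

Balls, derivatives and norms on $X$ refer to $g_U$, whose complex structure we call $J$. For $u\in\cC$, let $\varphi_u$ be the difference of the Legendre transforms of $u$ and $U$, viewed as a function on $(X,J)$. For $u\in\cH$, the corresponding K\"ahler form is $\omega_u=\omega+2\sqrt{-1}\partial\bar\partial\varphi_u$. For bounded $u$ and $v$ we have $\|\varphi_u-\varphi_v\|_\infty=\|u-v\|_\infty$.

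Let $\cD f=\frac1{\sqrt2}\big(\nabla^2f-\nabla^2f(J\cdot,J\cdot)\big)$. The Lichnerowicz operator $\cD^*\cD$ has principal part $\Delta^2$. For invariant functions,
\begin{equation}\label{D}
|\nabla f|^2=U^{ij}f_if_j,\qquad \langle\cD f,\cD\tilde f\rangle=U^{ik}U^{jl}f_{ij}\tilde f_{kl}.
\end{equation}

\begin{lem}\label{small}
Let $\psi$ be smooth and invariant.
\begin{enumerate}
\item[(a)] If $\|\psi\|_{C^2}\le c$, then $U+\psi\in\cH$ and $|R_{U+\psi}-\theta|\le C\|\psi\|_{C^4}$.
\item[(b)] If $\|\psi\|_{C^{2,1/4}}\le c$, then $\|\varphi_{U+\psi}\|_{C^{2,1/4}}\le C\|\psi\|_{C^{2,1/4}}$.
\end{enumerate}
\end{lem}

\begin{proof}
In a vertex chart, $\zeta_j=\sqrt{2x_j}\,e^{\sqrt{-1}y_j}$ are smooth coordinates on $X$, and $\zeta_j\psi_j=2\partial\psi/\partial\bar\zeta_j$. By Hadamard's lemma, $\|\psi_j\|_{C^{k,\alpha}}\le C\|\psi\|_{C^{k+2,\alpha}}$ locally, for $0\le\alpha<1$. The Euclidean Hessian of $\psi$ in these coordinates is $\psi_{ij}dx_idx_j+\sum\psi_j|d\zeta_j|^2$. So the same bound holds for the tensor $\psi_{ij}dx_idx_j=g_U(H\cdot,\cdot)$. Now
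$$g_{U+\psi}=g_U\big((I+H)(I+J^{-1}HJ)^{-1}\cdot,\cdot\big).$$
Hence $|R_{U+\psi}-\theta|\le C(\|H\|_{C^2}+\|H\|_{C^1}^2)\le C\|H\|_{C^2}$ by interpolation. This proves (a).

The $J$-holomorphic coordinates $Z_j=\exp(U_j+\sqrt{-1}y_j)$ are smooth positive multiples of the $\zeta_j$. The maps $Z_j\mapsto Z_je^{\psi_j}$ define a diffeomorphism $\Psi$ of $X$ with $\Psi^*\omega_{U+\psi}=\omega$. From
$$d(Z_je^{\psi_j})=e^{\psi_j}\big(dZ_j+d(Z_j\psi_j)-\psi_jdZ_j\big)$$
we see that $\Psi$ is within $C\|\psi\|_{C^{2,1/4}}$ of the identity in $C^{1,1/4}$. So $\|\omega_{U+\psi}-\omega\|_{C^{1/4}}\le C\|\psi\|_{C^{2,1/4}}$, and the Schauder estimate for $\Delta$ gives (b).
\end{proof}

\section{The Projection}

Fix $p\in P$ and $k\in\R$. For $u\in\cC$, let $G_{p,k}(u)$ be half the squared $L^2$ distance from $u$ to the closed convex set $\{v\in\cC: v(p)\le k\}$. We describe the nearest point by a set $\Omega=\Omega_{p,k}$ and a function $w=w_{p,k}$. If $u(p)\le k$, put $\Omega=\emptyset$ and $w=0$. Otherwise take $p$ as the origin and put
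$$\bar u(x)=(n+2)\int_0^1(u(sx)-k)s^n\,ds,\qquad
\rho(x)=\inf\Big\{\frac{\bar u(\lambda x)}{\lambda}:\lambda>0,\ \lambda x\in P\Big\},$$
with $\rho(0)=0$. The function $\bar u$ is convex, bounded below, and positive near $0$. The function $\rho$ is the positively homogeneous function generated by $\bar u$, so it is convex.

Let $\{se:0\le s\le b\}$, $|e|=1$, be the intersection of $P$ with a half line, and suppose that $\bar u(se)<\infty$ for $0<s<b$. This holds for almost every ray. If $\int_{\partial P}u<\infty$, it also holds for almost every ray in each facet through $p$. The function $\mu(s)=\bar u(se)/s$ tends to $+\infty$ as $s\to0$, and
\begin{equation}\label{mu}
\mu'(s)=(n+2)s^{-2}\big(u(se)-k-s\mu(s)\big).
\end{equation}
Let $\ell\in(0,b]$ be its first minimum point, so that $\rho(e)=\mu(\ell)$. Let $\Omega$ be the union of the segments $[0,\ell e]$. Put $w=u-k-\rho$ on $\Omega$ and $w=0$ elsewhere. On each ray, $w$ is convex on $[0,\ell]$. By the definition of $\mu$ and (\ref{mu}),
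\begin{equation}\label{ray}
w(0)>0,\qquad\int_0^\ell w\,s^n\,ds=0,\qquad w(\ell)\le0,\qquad w(\ell)=0\ \text{ if }\ell<b.
\end{equation}
So there is $s_0\in(0,\ell)$ such that $w$ is positive and decreasing on $[0,s_0)$ and negative on $(s_0,\ell)$.

\begin{lem}\label{proj}
The nearest point $v$ satisfies $u-v=w$ almost everywhere in $P$. If $\int_{\partial P}u<\infty$, then $u-v\ge w$ almost everywhere on $\partial P$. Moreover $\int_P|w|^q\le C\int_\Omega|u-k|^q$ for $q=1,2$.
\end{lem}

\begin{proof}
By (\ref{ray}), $\ell|\rho(e)|\le C\ell^{-n}\int_0^\ell|u-k|s^{n-1}ds$. This gives the last assertion.

Let $u_k$ be the supremum of the affine functions $l\le u$ with $l(0)\le k$, and let $\tilde v=\max(k+\rho,u_k)$. This function is convex on $P$, and $\tilde v(0)\le k$. On a ray, each such $l$ is at most $k+\rho$ at $s=0$ and at $s=\ell$. So $\tilde v=k+\rho$ on $[0,\ell]$. If $\ell<b$, then the convex function $u-k-\rho$ is negative just before $\ell$ and zero at $\ell$. So it is positive beyond $\ell$, and its supporting lines there are negative at $s=0$. Hence $\tilde v\le u$ on $(\ell,b]$, with equality at points of $P^\circ$. Let $v\le\tilde v$ be the lower semicontinuous extension of $\tilde v|_{P^\circ}$. It has the stated properties, and $v(0)\le k$.

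It remains to see that $v$ is nearest. If $v'\in\cC$ and $v'(0)\le k$, then $f(s)=(v'-v)(se)/s$ is nondecreasing on $(0,\ell)$. So
$$\int_0^\ell w\,(v'-v)\,s^{n-1}ds=\int_0^\ell w\,\big(f(s)-f(s_0)\big)s^nds\le0.$$
Thus $\langle u-v,v'-v\rangle\le0$, which characterizes the projection.
\end{proof}

We compare $w$ and $\Omega$ with the usual truncations. Let $\partial_pP$ be the union of the facets containing $p$.

\begin{lem}\label{compare}
(a) Let $\Pi\subset P$ be an $n$-dimensional convex polytope. With sums over the vertices $p$ of $\Pi$,
$$\int_\Pi(u-k)_+^2\le C\sum_pG_{p,k},\qquad
\int_{\Pi\cap\partial P}(u-k)_+\,d\sigma\le C\sum_p\int_{\partial_pP}|w_{p,k}|\,d\sigma .$$
In the second inequality we assume $\int_{\partial P}u<\infty$.

(b) If $u\ge k-N$ on $P$, $0<\gamma\le N$ and $0<\lambda\le\gamma/(2N)$, then
$$|\Omega|\le C\gamma^{-1}\lambda^{-n}\int_{p+\lambda(\Omega-p)}(u-k+\gamma)_+ .$$
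\end{lem}

\begin{proof}
(a) Let $x$ be interior to $\Pi$, with $u(x)>k$. Let $p$ be a vertex where a supporting affine function of $u$ at $x$ is largest. Then $u$ is nonincreasing from $p$ to $x$. Along this segment $s\mu(s)\ge\frac{n+2}{n+1}(u(se)-k)$, so $\mu'<0$ by (\ref{mu}). Hence $x\in\Omega_{p,k}$. Since $\rho$ is linear on rays,
$$u(x)-k\le2\big(u(\tfrac{p+x}2)-k\big)-\big(u(x)-k\big)=2w(\tfrac{p+x}2)-w(x).$$
Squaring and integrating gives the first inequality. For the second, apply the same argument inside each facet of $\Pi$ that lies in $\partial P$.

(b) On each ray, $\mu(\lambda\ell)\ge\mu(\ell)$ gives
$$\int_0^1(u(\lambda\ell se)-k)s^nds\ge\lambda\int_0^1(u(\ell se)-k)s^nds\ge-\frac{\gamma}{2(n+1)} .$$
Hence $\int_0^{\lambda\ell}(u-k+\gamma)_+s^{n-1}ds\ge\frac{\gamma}{2(n+1)}(\lambda\ell)^n$. Now integrate over $e$.
\end{proof}

Let $d(p)$ be the smallest nonzero number among the $l_j(p)$.

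\begin{prop}\label{key}
Along the weak flow, for almost every $t$,
$$\frac d{dt}G_{p,k}+c\int_{\partial_pP}|w|\,d\sigma\le C|\Omega|+\frac{C}{d(p)}\int_P|w| .$$
\end{prop}

\begin{proof}
The $L^2$ gradient of $G_{p,k}$ is $u-v$. We test (\ref{VI}) with $\frac12(u+v)$. Its Hessian is at least $\frac12D^2u$, and it equals $D^2u$ almost everywhere outside $\Omega$. By Lemma \ref{proj},
$$\frac d{dt}G_{p,k}\le2n\log2\,|\Omega|-\cL(u-v)\le C|\Omega|+C\int_P|w|-2\int_{\partial P}w\,d\sigma .$$
On a facet through $p$ we use polar coordinates. By (\ref{ray}) and Chebyshev's inequality for two decreasing functions,
\begin{align*}
\int_0^\ell w\,s^{n-2}ds&=\int_0^\ell w\Big(1-\frac{s^2}{s_0^2}\Big)s^{n-2}ds\ge\int_0^{s_0}w\Big(1-\frac{s^2}{s_0^2}\Big)s^{n-2}ds\\
&\ge\frac2{n+1}\int_0^\ell w_+s^{n-2}ds.
\end{align*}
In particular the left side is nonnegative, and so it is at least $\frac1{n+1}\int_0^\ell|w|s^{n-2}ds$.

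Now let $x$ lie on a facet $\{l_j=0\}$ with $l_j(p)>0$. If $w(x)\ne0$, then $w$ is convex on $[0,x]$, and (\ref{inf}) gives $-w(x)\le C\int_{1/2}^1|w(sx)|ds$. The volume element of the cone over this facet is $l_j(p)s^{n-1}ds\,d\sigma$. So the facet contributes at most $Cl_j(p)^{-1}\int_P|w|$.
\end{proof}

\section{$C^0$ Control}

We use twice the elementary fact behind De Giorgi's method. If $0\le a_{j+1}\le\kappa\,C^{j+1}a_j^{1+1/n}$ and $\kappa a_0^{1/n}$ is small in terms of $C$ and $n$, then $a_j\to0$.

\begin{proof}[Proof of Theorem \ref{C0}]
By (\ref{decay}) and (\ref{inf}), $\|u(t)\|_{L^2}\le CN$ and $u\ge-CN$. The function $u(Nt)/N$ still satisfies the inequality of Proposition \ref{key}, and we use nothing else about the flow. So we may assume $N=1$. Put
$$Y_q(k)=\int_P(u-k)_+^q,\qquad Y^\partial_q(k)=\int_{\partial P}(u-k)_+^q\,d\sigma,\qquad\Phi_2(k)=\sum_pG_{p,k},$$
where $p$ runs over the vertices of $P$. For $3\le q\le n$, put $\Phi_q(k)=\int_k^\infty\Phi_{q-1}(k')dk'$.

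Let $k\ge1$ and $0<\beta\le\frac12$. Lemma \ref{compare}(b), with $\gamma=\beta k/2$ and $\lambda=c\beta$, gives
$$k^q|\Omega_{p,k}|\le C\beta^{-n-2}\,Y_q((1-\beta)k),\qquad q=1,2.$$
Also $|u-k|\le(u-k)_++Ck$. So Lemma \ref{proj}, Lemma \ref{compare}(a) and Proposition \ref{key} give the case $q=2$ of
\begin{gather}
cY_q(k)\le\Phi_q(k)\le C\beta^{-n-2}\,Y_q((1-\beta)k),\label{g1}\\
\Phi_q(k)\Big|_{t_1}^{t_2}+c\int_{t_1}^{t_2}Y^\partial_{q-1}(k)\,dt\le C\beta^{-n-2}\int_{t_1}^{t_2}Y_{q-1}((1-\beta)k)\,dt,\label{g2}
\end{gather}
for $0\le t_1<t_2$. Integrating in $k$, we get these for $q=3,\dots,n$ in turn. All terms are finite. Indeed $\Phi_q$ is finite at $t=0$, and the previous step bounds $\|u(t)\|_{L^{q-1}}$ on finite time intervals. Since $(u-k)_+^{n-1}$ is convex, (\ref{sob}) gives
\begin{equation}\label{g3}
Y_n(k)^{1-1/n}\le CY^\partial_{n-1}(k).
\end{equation}

First take $q=n$, $k=1$, $\beta=\frac12$, and write $\Phi=\Phi_n(1)$. Then $1+\Phi$, $1+Y_n(1)$ and $1+\|u\|_{L^n}^n$ are comparable. As $\|u\|_{L^1}\le C$, interpolation gives $Y_{n-1}(\frac12)\le\eps\|u\|_{L^n}^{n-1}+C_\eps$ for every $\eps>0$. Hence
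$$\Phi(t_2)-\Phi(t_1)\le\int_{t_1}^{t_2}\big(C-c\,\Phi^{1-1/n}\big)dt .$$
Since $\Phi(0)\le C$, it follows that $\|u(t)\|_{L^n}\le C$ for all $t\ge0$.

Next let $t_0\ge K\ge1$, and put
$$k_j=K(2-2^{-j}),\qquad I_j=[t_0-\tfrac K2(1+2^{-j}),t_0],\qquad a_j=\frac1K\int_{I_j}Y_n(k_j)\,dt .$$
Then $a_0\le C$. Take $k=k_{j+1}$ and $(1-\beta)k=\frac12(k_j+k_{j+1})$, so that $Y_{n-1}((1-\beta)k)\le2^{j+2}K^{-1}Y_n(k_j)$. Choose $t_1\in I_j\setminus I_{j+1}$ at which $Y_n(k_j)\le2^{j+2}a_j$. Then (\ref{g1})--(\ref{g3}) give
$$\sup_{I_{j+1}}Y_n(k_{j+1})+\int_{I_{j+1}}Y_n(k_{j+1})^{1-1/n}dt\le C^{j+1}a_j .$$
So $a_{j+1}\le K^{-1}C^{j+1}a_j^{1+1/n}$. If $K$ is large in terms of $P$, then $a_j\to0$. By continuity in $L^2$, $u(t_0)\le2K$ for every $t_0\ge K$.
\end{proof}

We also need an estimate at small scales. From now on $0<r\le r_1$, where $r_1\le1$ is small in terms of $P$. For a function $z$ on $X$, put
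$$[z]_r=\sup_{q\in X}\Big(r^{-2n}\int_{B(q,r)}z^2\Big)^{1/2}.$$
If $E_r$ is the $r$-neighborhood of $E\subset X$, then Fubini's theorem gives
\begin{equation}\label{fub}
\int_Ez^2\le C|E_r|\,[z]_r^2 .
\end{equation}

\begin{prop}\label{local}
Given $M\ge1$ and $\eps'>0$, there is $\eps>0$, independent of $r$, with the following property. Let $V\in\cH$ satisfy $\frac12D^2U\le D^2V\le2D^2U$. Suppose that
$$|u(t)-V|\le Mr^2,\qquad [u(t)-V]_r\le\eps r^2\qquad\text{for }t\in[t_0-r^4/4,t_0].$$
Then $|u(t_0)-V|\le\eps'r^2$.
\end{prop}

\begin{proof}
Fix $x^*\in P$ and an adapted chart. Put $\xi_i=\sqrt{x_i^*}$ and $\nu_i=r(\xi_i+r)$. Let $0<\kappa\le1$. For $1\le s\le2$, let $\Pi_s\subset P$ be the box whose $i$-th side is
$$[(\xi_i-s\kappa r)^2,(\xi_i+s\kappa r)^2]\ \text{ if }\xi_i\ge3\kappa r,\qquad[0,(\xi_i+s\kappa r)^2]\ \text{ otherwise}.$$
It contains $x^*$, and its vertices satisfy $d(p)\ge\kappa^2r^2$. We have $D^2V\ge c\sum dx_i^2/x_i$ on $P$, and the reverse inequality holds up to a constant on $\Pi_2$. We combine these with
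\begin{equation}\label{breg}
(\sqrt a-\sqrt b)^2\le a\log\frac ab-a+b\le\frac{(a-b)^2}{b}.
\end{equation}
Subtract from $u$ and $V$ the tangent affine function of $V$ at the point with coordinates $(\xi_i+\kappa r)^2$. Then $V\ge0$ on $P$, and $V\le k_0:=C_0\kappa^2r^2$ on $\Pi_2$, where $C_0$ depends only on $P$. In the rest of the proof, $c$ and $C$ may depend on $M$ and $\kappa$.

\emph{Localization.} Let $p$ be a vertex of $\Pi_s$, and let $k_0\le k\le2k_0$. Then $w=w_{p,k}\le (u(p)-k)_+\le Mr^2$. On each ray, (\ref{ray}) and (\ref{inf}) give $w\ge-Cr^2$ on $[\ell/2,\ell]$, and then convexity gives $|w|\le Cr^2$ on $[0,\ell]$. So on each segment of $\Omega$, the function $V$ is within $Cr^2$ of an affine function. By (\ref{breg}), for $x\in\Omega\cap P^\circ$,
$$c\sum_i(\sqrt{x_i}-\sqrt{p_i})^2\le V(p)+V(x)-2V(\tfrac{p+x}2)\le Cr^2 .$$
Hence $|x_i-p_i|\le C\nu_i$. Let $G=\sum_pG_{p,k}$, summed over the vertices of $\Pi_s$. Lemma \ref{compare}(a) and Proposition \ref{key} give
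\begin{equation}\label{l1}
\begin{gathered}
c\int_{\Pi_s}(u-k)_+^2\le G\le Cr^4\sum_p|\Omega_{p,k}|,\\
\frac{dG}{dt}+c\int_{\Pi_s\cap\partial P}(u-k)_+\,d\sigma\le C\sum_p|\Omega_{p,k}|.
\end{gathered}
\end{equation}
Each $\sqrt{x_i}$ is Lipschitz on $X$. So the $r$-neighborhood of the preimage of $\Pi_2$ has volume at most $C\prod\nu_i\le C|\Pi_2|$. By (\ref{fub}),
\begin{equation}\label{l2}
|\Pi_2|^{-1}\int_{\Pi_2}|u(t)-V|\le C\eps r^2 .
\end{equation}

\emph{Iteration.} Divide $x_i$ by $\nu_i$, the functions and levels by $r^2$, time by $r^4$, and $G$ by $r^4\prod\nu_i$. The facet $\{x_i=0\}$ meets $\Pi_2$ only if $\nu_i\le4r^2$. So (\ref{l1}) and (\ref{l2}) now hold with $r=1$. The sides of $\Pi_s$ have length between $c$ and $C$. Its facets not in $\partial P$ move with speed at least $c$ as $s$ varies. The sets $\Omega\cap P^\circ$ have diameter at most $C$. Put
$$s_j=1+2^{-j},\quad k_j=k_0(2-2^{-j}),\quad I_j=[t_0-s_j/8,t_0],\quad a_j=\int_{I_j}\int_{\Pi_{s_j}}(u-k_j)_+ .$$
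By (\ref{l2}), $a_0\le C\eps$. Let $\Pi=\Pi_{s_{j+1}}$, $k=k_{j+1}$ and $f=(u-k)_+$. For a vertex $p$ of $\Pi$, Lemma \ref{compare}(b) with $\gamma=k_{j+1}-k_j$ and $\lambda=c2^{-j}$ gives
$$|\Omega_{p,k}|\le C^{j+1}\int_{\Pi_{s_j}}(u-k_j)_+ .$$
On a facet of $\Pi$ not in $\partial P$, the convex function $f$ is at most its mean over centered normal segments of length $c2^{-j}$. So its integral over such a facet satisfies the same bound. Integrate (\ref{l1}) from a time in $I_j\setminus I_{j+1}$ at which $G$ is at most its mean on that interval, and use (\ref{sob}). We obtain
$$\sup_{I_{j+1}}\int_\Pi f^2+\int_{I_{j+1}}\|f\|_{L^{n/(n-1)}(\Pi)}\,dt\le C^{j+1}a_j .$$
By H\"older's and Chebyshev's inequalities,
$$\int_\Pi(u-k_{j+2})_+\le\|f\|_{L^{n/(n-1)}(\Pi)}\Big(C4^j\int_\Pi f^2\Big)^{1/n}.$$
So $a_{j+2}\le C^{j+1}a_j^{1+1/n}$, and $a_{2j}\to0$ if $\eps$ is small.

In the original scale, this says that $u(t_0,x^*)\le2C_0\kappa^2r^2$. By (\ref{inf}) and (\ref{l2}), $u(t_0,x^*)\ge-C_1\kappa^2r^2-C\eps r^2$, where $C_1$ depends only on $P$. Since $0\le V(x^*)\le C_0\kappa^2r^2$, it suffices to choose first $\kappa$ and then $\eps$ small.
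\end{proof}

\section{The Local Energy Inequality}

Fix a radial function $\chi_0$, smooth and supported in the unit ball of $\R^{2n}$, with integral $1$ and vanishing second moments. Put
$$S_rf(q)=\int_{T_qX}f(\exp_q(r\xi))\chi_0(\xi)\,d\xi .$$
This operator preserves constants and $\T$-invariance, and $|\nabla^jS_rf|(q)\le C_jr^{-j-2n}\int_{B(q,r)}|f|$.

Fix $q\in X$. Let $d_q$ be the distance to the orbit of $q$, let $O_r=\{d_q<r\}$, and put $\eta=c\exp(-S_rd_q/r)$. Then $\eta$ is invariant, $0<\eta\le1$, $\eta$ is comparable to $e^{-d_q/r}$, and
$$r|\nabla\eta|+r^2|\nabla^2\eta|\le C\eta .$$
A maximal $r$-separated subset of the orbit shows that $|O_{mr}|\le Cm^{2n}|O_r|$ for $m\ge1$. So (\ref{fub}) gives
\begin{equation}\label{t1}
\int\eta z^2\le C|O_r|\,[z]_r^2 .
\end{equation}
If $x,x'\in O_r$, then the Haar measure of the elements of $\T$ moving $x$ into $B(q,r)$ is at most that of the elements moving $x'$ into $B(q,3r)$. Averaging over $x'$, we see that it is at most $Cr^{2n}/|O_r|$. For $\chi$ supported in $B(q,r)$, let $\chi^\sharp$ be $|O_r|r^{-2n}$ times its $\T$-average. Then $\chi^\sharp$ is supported in $O_r$, and
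\begin{equation}\label{t2}
|\nabla^j\chi^\sharp|\le C\sup|\nabla^j\chi|,\qquad\int f\chi^\sharp=|O_r|\,r^{-2n}\int f\chi\quad\text{for invariant }f .
\end{equation}
In particular, $r^{-2n}\int_{B(q,r)}f\le C|O_r|^{-1}\int\eta f$ for invariant $f\ge0$.

In this section $V=U+\psi\in\cH$ with $|\cD\psi|\le\frac12$, and $z=u-V$. For an invariant function $f$, write
$$a(f)=(D^2V)^{-1/2}D^2f\,(D^2V)^{-1/2},\qquad\partial f=(D^2V)^{-1/2}Df .$$
By (\ref{D}), their norms are comparable to $|\cD f|$ and $|\nabla f|$. Let $a=a(z)$, $A=I+a$ and $h=h(A)$. Note that $|a|\le C(\sqrt h+h)$.

\begin{lem}\label{grad}
If $u\in\cH$ and $|z|\le\gamma r^2$ with $0<\gamma\le1$, then
$$r^{-2}\int\eta|\nabla z|^2\le C\gamma\int\eta h+C\gamma^{-1}r^{-4}\int\eta z^2 .$$
\end{lem}

\begin{proof}
Apply (\ref{ibp}) to $U$ and $f=\eta z^2$. Expanding, and absorbing the term $4z\langle\nabla\eta,\nabla z\rangle$, we get
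$$\int\eta|\nabla z|^2\le C\int\eta|z||a|+Cr^{-2}\int\eta z^2+C\int_{\partial P}\eta z^2d\sigma .$$
Put $b=\gamma r^2$. Then $|z||a|\le C(bh+b^{-1}z^2)$, so only the boundary term remains. In a chart adapted to a point of the facet $\{x_1=0\}$, consider the segment $0\le x_1\le b$ from that point. Its Riemannian length is at most $Cr$, so $\eta$ varies along it by a bounded factor. On it, $x_1|z_{11}|\le C|a|$. Average the identity
$$z(0)=2z(s)-z(2s)+\int_0^{2s}\min(x_1,2s-x_1)\,z_{11}\,dx_1$$
over $0<s<b/2$. This gives $|z(0)|\le C\int_0^b(b^{-1}|z|+\sqrt h+h)\,dx_1$. Multiply by $|z(0)|$. Using Young's inequality on the first two terms and $|z(0)|\le b$ on the last, we obtain
$$z(0)^2\le C\int_0^b(b^{-1}z^2+bh)\,dx_1 .$$
Multiplying by $\eta$ and integrating over $\partial P$ finishes the proof.
\end{proof}

The usual competitor $u-\eta z$ need not be convex, even if $z$ is small. We correct it by a quadratic term. Let $\Gamma(z)=z-\Lambda z^2/r^2$.

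\begin{lem}\label{cut}
There are $\Lambda,\delta,s_*>0$, depending only on $P$ and with $8\Lambda\delta\le1$, such that the following holds. Let $0<s\le s_*$ and $|\cD\psi|\le s$. Let $u\in\cC$ satisfy $\cM(u)<\infty$ and $|z|\le\delta r^2$. Let $\zeta$ be smooth, invariant and supported in $O_r$, with $|\cD\zeta|\le s^3$. Then $v=u-s\eta\Gamma(z)+\zeta$ is convex, $z\in H^1(X)$, and
$$\cE_V(v)-\cE_V(u)+\frac s{r^2}\int\eta|\nabla z|^2\le\langle z,\cD^*\cD\zeta\rangle+C\int|\cD\zeta|^2+\frac{Cs}{r^4}\int\eta z^2 .$$
\end{lem}

\begin{proof}
By the approximation and semicontinuity in Lemma \ref{energy}, it suffices to treat $u\in\cH$ with $|z|\le2\delta r^2$. Then $\frac12\le\Gamma'\le\frac32$. The Hessian of $u-s\eta\Gamma(z)$ relative to $D^2V$ is
$$A_0=(1-s\eta\Gamma')A+s\eta\Gamma'(I+B),$$
where
$$B=\frac{2\Lambda}{r^2\Gamma'}\,\partial z\otimes\partial z-\frac{\partial\eta\otimes\partial z+\partial z\otimes\partial\eta}{\eta}-\frac{\Gamma}{\Gamma'}\frac{a(\eta)}{\eta}.$$
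Completing the square gives $B\ge-(C\Lambda^{-1}+C\delta)I$. Fix $\Lambda$ large, so that $B\ge-\frac12I$ for all small $\delta$. Put $Q=r^{-2}|\nabla z|^2+r^{-4}z^2$. Then $|B|\le C(\sqrt Q+Q)$, and so $h(I+B)\le C\min(|B|,|B|^2)\le CQ$. By convexity,
\begin{equation}\label{c1}
A_0\ge\frac{s\eta}4I,\qquad h(A_0)\le h-\frac{s\eta}2h+Cs\eta Q .
\end{equation}

Let $m=a(\zeta)$, so that $|m|\le Cs^3$. On $O_r$ we have $\eta\ge c$, so $A_0+m\ge\frac12A_0$ if $s_*$ is small. Thus $v\in\cH$. We claim that on $O_r$
\begin{equation}\label{c2}
h(A_0+m)\le h(A_0)+\tr(am)+Cs^2(h+Q)+C|m|^2 .
\end{equation}
The gradient of $h$ at $A_0$ is $I-A_0^{-1}$. Where $h+Q$ is below a small constant, $a$ and $B$ are small and
$$|I-A_0^{-1}-a|\le Cs\sqrt{h+Q}+C(h+Q).$$
There (\ref{c2}) follows from Taylor's formula. At the other points $h+Q\ge c$. There we use $h(A_0+m)-h(A_0)\le C|m|/s\le Cs^2$ and $|\tr(am)|\le Cs^3(1+h)$. This proves the claim.

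By (\ref{D}) and $|\cD\psi|\le s$, we also have
$$|\tr(am)-\langle\cD z,\cD\zeta\rangle|\le Cs|a||m|\le Cs^2h+C|m|^2 .$$
Integrating (\ref{c1}) and (\ref{c2}), we get for small $s_*$
$$\cE_V(v)-\cE_V(u)\le-\frac s4\int\eta h+Cs\int\eta Q+\langle z,\cD^*\cD\zeta\rangle+C\int|\cD\zeta|^2 .$$
These constants do not depend on $\delta$. Add $sr^{-2}\int\eta|\nabla z|^2$ to both sides, apply Lemma \ref{grad} with $\gamma=2\delta$ on the right, and fix $\delta$ small.
\end{proof}

Now let $u$ be the weak flow, let $V$ be independent of time, and put
$$F=R_V-\theta,\qquad E(t)=\int\eta\Big(\frac{z^2}2-\frac{\Lambda z^3}{3r^2}\Big).$$
On a time interval where $|z|\le\delta r^2$, the function $E$ is comparable to $\int\eta z^2$, and $E'=\langle z_t,\eta\Gamma(z)\rangle$. By (\ref{VI}) and (\ref{split}), $\langle z_t+F,u-v\rangle\le\cE_V(v)-\cE_V(u)$. This gives the following.

\begin{cor}\label{cacc}
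On such an interval, with $s,\psi,\zeta$ as in Lemma \ref{cut}, for almost every $t$,
$$s\Big(E'+r^{-2}\!\int\eta|\nabla z|^2\Big)\le\langle z_t+F,\zeta\rangle+\langle z,\cD^*\cD\zeta\rangle+C\!\int|\cD\zeta|^2+Cs\!\int\eta\big(r^{-4}z^2+r^4F^2\big).$$
\end{cor}

\section{Compactness and Regularity}

Fix a time $t_0>1$.

\begin{defn}
A smooth invariant function $\psi$ is an \emph{$(r,\eps)$-approximation} if $\|\psi\|_{C^4}\le\eps r^{-2}$, and if $z=u-U-\psi$ satisfies $|z|\le\delta r^2$ on $[t_0-r^4,t_0]\times P$ and
$$r^{-2n-4}\int_{t_0-r^4}^{t_0}\int_{B(q,r)}z^2\le(\eps r^2)^2\qquad\text{for all }q\in X.$$
\end{defn}

\begin{prop}\label{improve}
There are $\tau\in(0,\frac14)$ and $\eps_1\in(0,r_1]$, depending only on $P$, with the following property. Let $\psi$ be an $(r,\eps)$-approximation, where $r$, $\eps$ and $\|\psi\|_{C^2}$ are at most $\eps_1$. Then there is a $(\tau r,\tau^{1/2}\eps)$-approximation $\psi'$ with $\|\psi'-\psi\|_{C^j}\le C\eps r^{2-j}$ for $j\le3$.
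\end{prop}

\begin{proof}
The number $\tau$ is fixed at the end, and $\eps_1$ depends on it. Let $\bar z$ be the time average of $z$ over $[t_0-\tau^4r^4,t_0]$, and put $\psi'=\psi+S_{\tau r}\bar z$. Then $\|\psi'-\psi\|_{C^j}\le C(\tau)\eps r^{2-j}$ for $j\le 3$.

By Lemma \ref{small}(a), $|F|\le C\eps r^{-2}$. Apply (\ref{t1}) to $(\int z^2dt)^{1/2}$, and use Corollary \ref{cacc} with $s=s_*$ and $\zeta=0$. Integrating from a suitable time in $[t_0-r^4,t_0-r^4/2]$, we get, for every $q$ and with $I=[t_0-r^4/2,t_0]$,
\begin{equation}\label{b1}
\sup_IE+r^{-2}\int_I\int\eta|\nabla z|^2\le C\eps^2r^4|O_r| .
\end{equation}
By (\ref{t2}), $[z(t)]_r\le C\eps r^2$ on $I$. If $\eps_1$ is small, Proposition \ref{local} gives $|z|\le\frac12\delta\tau^2r^2$ on $[t_0-r^4/4,t_0]$. Hence $|u-U-\psi'|\le\delta(\tau r)^2$ there. It remains to prove that for every $q$
\begin{equation}\label{goal}
\begin{gathered}
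(\tau r)^{-2n-4}\int_{t_0-\tau^4r^4}^{t_0}\int_{B(q,\tau r)}(z-S_{\tau r}\bar z)^2\le(\tau^{5/2}\eps r^2)^2,\\
\sum_{j\le4}|\nabla^jS_{\tau r}\bar z|(q)\le\tfrac12\tau^{-3/2}\eps r^{-2}.
\end{gathered}
\end{equation}

Suppose that (\ref{goal}) fails along a sequence of flows, approximations and points, with $r$, $\eps$ and $\|\psi\|_{C^2}$ tending to $0$. We write the index $i$ only on the rescaled functions
$$Z_i(t,\xi)=\frac{z(t_0+r^4t,\exp_q(r\xi))}{\eps r^2},\qquad F_i(\xi)=\frac{r^2}{\eps}F(\exp_q(r\xi)),$$
defined on $[-\frac12,0]\times B_1$, where $B_1\subset\R^{2n}$. Then $|F_i|\le C$. By (\ref{b1}) and (\ref{t2}), $Z_i$ is bounded in $L^\infty_tL^2_\xi\cap L^2_tH^1_\xi$. These bounds do not depend on $\tau$.

Fix $\chi\in C_c^\infty(B_1)$, regarded also as a function on $B(q,r)$, and fix $s\le s_*$. Put $\zeta=\pm s^{1/2}\eps r^2\chi^\sharp$. By (\ref{t2}), $|\cD\zeta|\le C_\chi s^{1/2}\eps$, so Corollary \ref{cacc} applies for large $i$. Integrating it over a subinterval $I'\subset I$, with both signs, and using (\ref{b1}), we find
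$$\Big|\int_{I'}\big(\langle z_t+F,\zeta\rangle+\langle z,\cD^*\cD\zeta\rangle\big)dt\Big|\le C_\chi\,s\,\eps^2r^4|O_r| .$$
Divide by $s^{1/2}\eps^2r^4|O_r|$ and use (\ref{t2}). The operator $\cD^*\cD$ commutes with $\T$, and after rescaling it converges to the Euclidean $\Delta^2$. Therefore
$$\limsup_{i\to\infty}\ \sup_{t_1<t_2}\ \Big|\int Z_i\chi\,d\xi\,\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int(Z_i\Delta^2\chi+F_i\chi)\,d\xi\,dt\Big|\le C_\chi s^{1/2}.$$
As $s$ is arbitrary, the upper limit is zero. So, along a subsequence, $\int Z_i\chi$ converges uniformly in $t$ for every $\chi$. Together with the $L^2_tH^1_\xi$ bound and Rellich's theorem, this gives $Z_i\to Z$ strongly in $L^2$. The limit satisfies, in the sense of distributions,
$$|Z_t+\Delta^2Z|\le C,\qquad\|Z\|_{L^2}\le C .$$

Interior $L^p$ estimates for this equation, with $p$ large, apply on $(-\frac14,0)\times B_{1/2}$. They bound the space derivatives of $Z$ up to order three, and its $C^{3/4}$ norm in time. The Euclidean operator $S_\tau$ reproduces quadratic polynomials. So, if $\bar Z$ is the average of $Z$ over $(-\tau^4,0)$,
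$$|Z-S_\tau\bar Z|\le C\tau^3\ \text{ on }(-\tau^4,0)\times B_\tau,\qquad|\nabla^4S_\tau\bar Z|(0)\le C\tau^{-1}.$$
Here $C$ does not depend on $\tau$, and we fix $\tau$ so that $C\tau^{1/2}$ is sufficiently small. The rescalings of $S_{\tau r}\bar z$ converge smoothly to $S_\tau\bar Z$ on $B_\tau$. The terms with $j<4$ in (\ref{goal}) carry an extra factor $r^{4-j}\to0$. So (\ref{goal}) holds for large $i$, a contradiction.
\end{proof}

To pass from $C^{2,\alpha}$ to $C^\infty$ we use He's theorem \cite[Theorem 2.1]{He1}. Fix a smooth K\"ahler metric and $0<\alpha<1$. There is $T_*\in(0,1]$ such that every potential that is small enough in the little H\"older space $c^{2,\alpha}$ starts a Calabi flow $\varphi(t)$ on $[0,T_*]$. This solution is continuous and small in $c^{2,\alpha}$, it satisfies a uniform bound on $t^{1/2}(\|\varphi\|_{C^{4,\alpha}}+\|\varphi_t\|_{C^\alpha})$, and it is unique in the corresponding weighted class. By parabolic Schauder estimates it is smooth for $t>0$, with uniform $C^k$ bounds at time $T_*/2$.

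\begin{proof}[Proof of Theorem \ref{reg}]
Suppose first only that $|u-U|\le\eps$ on $[t_0-1,t_0]$. If $\eps_0$ is small, then $\psi_0=0$ is an $(\eps_1,C\eps)$-approximation. Proposition \ref{improve} gives inductively $(\tau^m\eps_1,C\tau^{m/2}\eps)$-approximations $\psi_m$ with
$$\|\psi_{m+1}-\psi_m\|_{C^2}\le C\tau^{m/2}\eps,\qquad\|\psi_{m+1}-\psi_m\|_{C^3}\le C\tau^{-m/2}\eps .$$
The first bound keeps $\|\psi_m\|_{C^2}\le\eps_1$, so the induction continues. By interpolation, $\|\psi_{m+1}-\psi_m\|_{C^{2,1/4}}\le C\tau^{m/4}\eps$. Also $\psi_m\to u(t_0)-U$ uniformly. Using Lemma \ref{small}(b) and passing to the limit,
\begin{equation}\label{holder}
\|u(t_0)-U\|_{C^{2,1/4}}+\|\varphi_{u(t_0)}\|_{C^{2,1/4}}\le C\eps .
\end{equation}

Under the hypothesis of the theorem, (\ref{holder}) also holds at $t_1=t_0-T_*/2$, where $T_*$ corresponds to $g_U$ and $\alpha=\frac18$. Start He's solution from $\varphi_{u(t_1)}$. It is invariant by uniqueness. Its symplectic potentials, plus $t(\theta-\underline R)$, form a smooth modified Calabi flow for $0<t\le T_*$ that tends uniformly to $u(t_1)$ as $t\to0$. By uniqueness of the weak flow, this is $u(t_1+t)$. At $t=T_*/2$ the modification is a fixed automorphism, so the $C^k$ bounds follow.
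\end{proof}

\section{Relative $K$-Stability and Convergence}

\begin{proof}[Proof of Theorem \ref{main}]
Subtract from $u_0$ its $L^2$ projection to the affine functions. This changes the flow by a fixed automorphism, and it increases $\|u_0\|_{L^n}$ by at most a constant factor. Then $u(t)$ is orthogonal to the affine functions for all $t$.

We first reach a bound that is independent of $u_0$. Let $u\in\cC$ be bounded and orthogonal to the affine functions, and let $\tilde u\ge0$ be $u$ minus a supporting affine function at $x_0$. By (\ref{sob}) and stability, $\|u\|_{L^1}\le C\|\tilde u\|_{L^1}\le C\cL(u)$. Since $h(A)\ge\frac12\tr A-C$, formula (\ref{ibp}) gives
$$\cE_U(u)\ge\tfrac12\cL(u)-C\ge c\|u\|_{L^1}-C .$$
Suppose that $\|u(t_1)\|_{L^n}\le N$ with $N\ge1$, and let $t_2=t_1+KN$ with $K$ large. Theorem \ref{C0} gives $|u(t_2)|\le CN$. By (\ref{decay}), $\|u(t_2)\|_{L^1}\le C(1+N/K)$. So
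$$\|u(t_2)\|_{L^n}^n\le CN^{n-1}(1+N/K)\le(N/2)^n,$$
provided that $K$ and $N$ exceed constants depending only on $P$. We repeat this until $N$ is below that constant. The times form a geometric series. Applying Theorem \ref{C0} once more, we find $T_1\le C(1+\|u_0\|_{L^n})$ such that $|u(t)|\le C$ for all $t\ge T_1$.

By (\ref{decay}), $\cE_U(u(t))\le C/(t-T_1)$. The convex functions that are bounded by $C$ and orthogonal to the affine functions form a compact subset of $L^2$. On it, the lower semicontinuous functional $\cE_U$ vanishes only at $U$. So $\|u(t)-U\|_{L^2}\to0$ as $t-T_1\to\infty$, at a rate depending only on $P$. By Proposition \ref{local} with $V=U$ and $r=r_1$, the same holds in $L^\infty$. Theorem \ref{reg} now gives $T\le T_1+C$ such that the flow is smooth for $t\ge T$, with
$$|\cD(u-U)|\le\tfrac12,\qquad\|u-U\|_{C^2}\le C,\qquad\|\varphi_u\|_{C^k}\le C_k .$$

The operator $\cD^*\cD$ is elliptic, and by (\ref{D}) the invariant functions in its kernel are affine. So for $t\ge T$,
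$$\cE_U(u)\ge c\int|\cD(u-U)|^2\ge c\|u-U\|_{L^2}^2 .$$
By (\ref{decay}), $\|u(t)-U\|_{L^2}\le Ce^{-c(t-T)}$. Interpolation with the $C^2$ bound gives exponential decay of $\|\varphi_u\|_\infty=\|u-U\|_\infty$. Finally, $\|\varphi_u\|_{C^k}\le C_k\|\varphi_u\|_\infty^{1/2}\|\varphi_u\|_{C^{2k}}^{1/2}$ gives the decay of all derivatives, at a rate independent of $k$.
\end{proof}

\section{Discussion}\label{disc}

Uniform stability is necessary in Theorem \ref{main}, since the limit is extremal \cite{CLS}. The remaining hypothesis and the bound on $T$ are also sharp.

\begin{prop}
Let $P$ be uniformly relatively $K$-stable.
\begin{enumerate}
\item[(a)] If $2\le p<n$, there is a convex $u_0\in L^p(P)$ whose weak flow is unbounded at every time. In particular it never becomes smooth.
\item[(b)] There are smooth initial potentials $u_0$ with arbitrarily large $L^n$ norm for which any time $T$ with the properties in Theorem \ref{main} satisfies $T\ge c\|u_0\|_{L^n}$.
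\end{enumerate}
\end{prop}

\begin{proof}
If $f$ is continuous and convex, then $\cM(u+f)\le\cM(u)+\cL(f)$. So (\ref{VI}) gives
\begin{equation}\label{slow}
\langle u(t),f\rangle\ge\langle u_0,f\rangle-t\cL(f).
\end{equation}
(a) In a vertex chart, put $l=x_1+\dots+x_n$ and $u_0=U+l^{-b}$, with $1<b<n/p$. Take $f=(\eps-l)_+$ with $\eps$ small. Then $\int_Pf=c\eps^{n+1}$ and $\cL(f)\le C\eps^n$. By (\ref{slow}), $\sup u(t)\ge\eps^{-b}-C-Ct\eps^{-1}$. Now let $\eps\to0$.

(b) Fix a smooth convex $f\neq0$ orthogonal to the affine functions, and let $u_0=U+Nf$. The limit of the flow is $U$. By (\ref{slow}), $\langle u(T)-U,f\rangle\ge N\|f\|_{L^2}^2-T\cL(f)$. The estimate of Theorem \ref{main} bounds the oscillation of $\varphi_{u(T)}$, and hence the left side, independently of $N$.
\end{proof}

Thus for $n\ge3$ the weak Calabi flow does not regularize all initial data in $L^2$, although they are at finite Mabuchi distance from $U$. For $n=2$ it does, by Theorem \ref{main}.

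Both the projection and the cut-off use the convexity of symplectic potentials, so we do not obtain Conjecture \ref{conj} without toric symmetry. Nor do we decide whether, for $n\ge3$, relative $K$-stability tested on piecewise linear functions implies the uniform condition. It would also be interesting to know how large the set of singular times in $[0,T]$ can be.

\begin{thebibliography}{99}

\bibitem{A} M. Abreu, {\em K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998), 641--651.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, {\em Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Ap} V. Apostolov, {\em The K\"ahler geometry of toric manifolds}, lecture notes.

\bibitem{BDL} R. Berman, T. Darvas and C.H. Lu, {\em Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017), 2945--2988.

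\bibitem{B} H. Brezis, {\em Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{CLS} B. Chen, A.-M. Li and L. Sheng, {\em Uniform K-stability for extremal metrics on toric varieties}, J. Differential Equations 257 (2014), 1487--1500.

\bibitem{CC} X.X. Chen and J. Cheng, {\em On the constant scalar curvature K\"ahler metrics (II): Existence results}, J. Amer. Math. Soc. 34 (2021), 937--1009.

\bibitem{CLWZ} X.X. Chen, H. Li, B. Wang and K. Zheng, {\em Long-time existence of the Calabi flow on compact K\"ahler surfaces}, arXiv:2612.22487.

\bibitem{D1} S.K. Donaldson, {\em Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002), 289--349.

\bibitem{D2} S.K. Donaldson, {\em Conjectures in K\"ahler geometry}, Strings and geometry, Clay Math. Proc. 3, Amer. Math. Soc., 2004, 71--78.

\bibitem{E} L.C. Evans, {\em Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. 95 (1986), 227--252.

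\bibitem{G} V. Guillemin, {\em Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.

\bibitem{He1} W. He, {\em Local solution and extension to the Calabi flow}, arXiv:0904.0978.

\bibitem{He2} W. He, {\em On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. 372 (2019), 5595--5619.

\bibitem{H1} H. Huang, {\em Toric surfaces, $K$-stability and Calabi flow}, arXiv:1207.5964.

\bibitem{H2} H. Huang, {\em Convergence of the Calabi flow on toric varieties and related K\"ahler manifolds}, arXiv:1207.5969.

\bibitem{H3} H. Huang, {\em Calabi flow on toric varieties with bounded Sobolev constant, I}, arXiv:1406.6585.

\bibitem{HZ} H. Huang and K. Zheng, {\em Stability of Calabi flow near an extremal metric}, arXiv:1007.4571.

\bibitem{LWZ} H. Li, B. Wang and K. Zheng, {\em Regularity scales and convergence of the Calabi flow}, J. Geom. Anal. 28 (2018), 2050--2101.

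\bibitem{LZZ} H. Li, L. Zhang and K. Zheng, {\em Calabi flow with bounded $L^p$ scalar curvature}, arXiv:2312.05816.

\bibitem{O} OpenAI, {\em A finite-time singularity of Calabi flow on projective space}, preprint, September 2026, github.com/openai/math.

\bibitem{Sa} O. Savin, {\em Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{St} J. Streets, {\em Long time existence of minimizing movement solutions of Calabi flow}, Adv. Math. 259 (2014), 688--729.

\bibitem{S2} G. Sz\'ekelyhidi, {\em Remark on the Calabi flow with bounded curvature}, arXiv:1209.2649.

\end{thebibliography}
\end{document}
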